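\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
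\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimH}{\dim_{\mathrm{H}}}
\newcommand{\dimA}{\dim_{\mathrm{A}}}
\newcommand{\dimqA}{\dim_{\mathrm{qA}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title[Slices of Self-affine Sets]{Slices and Assouad-type Dimensions of Planar Self-affine Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest dimension of the intersection of a line with a strongly separated planar self-affine set defined over the algebraic numbers.
It is the larger of two quantities: the affinity dimension minus one, and the supremum of the dimensions of the subsystems which preserve a line.
No domination, irreducibility or homogeneity is assumed.
We deduce formulas for the Assouad and quasi-Assouad dimensions of dominated irreducible systems, and of non-conformal systems which contain an irrational rotation.
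In particular, when such a set has Hausdorff dimension at least one, its Assouad dimension can be larger only because of an exact overlap in a projection.
The main step is a rigidity theorem for projections of arbitrary ergodic measures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Hausdorff dimension of a strongly separated planar self-affine set is well understood.
B\'ar\'any, Hochman and Rapaport \cite{BHR} proved that, under mild conditions on the matrices, it equals the affinity dimension.
The Assouad dimension, which measures the thickest part of a set, is more delicate.
It can exceed the Hausdorff dimension even when their theorem applies \cite{BKY}.

Work on this problem has been guided by the principle that the Assouad dimension is the dimension of a projection plus the dimension of the largest slice; see \cite[Question~17.5.1]{Fra}.
The principle goes back to Mackay's computation for carpets \cite{Mac}.
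It was established for classes of irreducible sets in \cite{BKR,BKY}, for overlapping rectangular sets with weakly separated projection by Fraser and Rutar \cite{FR}, and for all strongly separated dominated sets by Anttila and Rutar \cite{AR}.
For a carpet with a grid structure, the largest slice can be read off from the columns.
For an irreducible set, these results replace one unknown by another.

Bounding \emph{every} slice of a dynamically defined set is a problem of the type raised by Furstenberg \cite{Fur}.
It was solved for products of $\times2$- and $\times3$-invariant sets, and for homogeneous self-similar sets with an irrational rotation, by Shmerkin \cite{Shm} and Wu \cite{Wu}.
Shmerkin and Usuki \cite{SU} recently treated non-homogeneous self-similar sets under a Diophantine condition on the rotations.
For irreducible self-affine sets, B\'ar\'any, K\"aenm\"aki and Yu \cite{BKY} showed that an embedded carpet can produce an exceptionally large slice, and asked whether large slices are typically absent.

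In this paper we compute the dimension of the largest slice of every strongly separated planar self-affine set with algebraic parameters.
We show that it exceeds the expected value only when compositions of the maps form columns, as they do in a carpet, and that the columns then determine its value.
This leads to formulas for Assouad-type dimensions in terms of the maps alone.

\subsection{Assouad-type dimensions}
We use Euclidean norms, closed balls, and logarithms to base $2$.
Let $N_r(F)$ be the least number of balls of radius $r$ which cover a bounded set $F$.
The \emph{Assouad dimension} $\dimA F$ is the infimum of those $d\geq0$ for which there is a constant $C$ with
\begin{equation}\label{e:assouad}
N_r(F\cap B(x,R))\leq C(R/r)^d
\end{equation}
for all $x\in F$ and $0<r\leq R\leq1$.
If \eqref{e:assouad} is required only for $r\leq R^{1/\theta}$, the infimum increases with $\theta\in(0,1)$.
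Its limit as $\theta\to1$ is the \emph{quasi-Assouad dimension} $\dimqA F$ of L\"u and Xi \cite{LX}.
One always has $\dimH F\leq\dimqA F\leq\dimA F$; see \cite{Fra}.

\subsection{Iterated function systems and separation conditions}
Throughout, $\cI$ is a finite set with at least two elements and $T_i(x)=A_ix+v_i$, $i\in\cI$, are invertible affine maps of $\R^2$ with $\|A_i\|<1$.
The attractor of this iterated function system (IFS) is denoted by $K$.
We always assume the \emph{strong separation condition} (SSC): the sets $T_i(K)$ are pairwise disjoint.
The IFS is \emph{algebraic} if all entries of the $A_i$ and $v_i$ are algebraic numbers.

For a word $\sigma=i_1\cdots i_n$ put $T_\sigma=T_{i_1}\circ\cdots\circ T_{i_n}$ and $A_\sigma=A_{i_1}\cdots A_{i_n}$.
Let $\varphi^d(A)=\|A\|^d$ for $0\leq d\leq1$ and $\varphi^d(A)=\|A\|^{2-d}|\det A|^{d-1}$ for $1\leq d\leq2$.
The \emph{affinity dimension} is the unique $s\in(0,2)$ such that
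\[
\lim_{n\to\infty}\frac1n\log\sum_{\sigma\in\cI^n}\varphi^s(A_\sigma)=0.
\]
It bounds the upper box dimension of $K$ \cite{Fal}.

The IFS is \emph{irreducible} if the $A_i$ have no common invariant line, and \emph{strongly irreducible} if they have no common invariant finite union of lines.
It is \emph{non-conformal} if $\|A_\sigma\|^2/|\det A_\sigma|$ is unbounded.
It is \emph{dominated} if this ratio grows exponentially in the length of $\sigma$, uniformly in $\sigma$; positive matrices have this property.
It \emph{contains an irrational rotation} if some $A_\sigma$ has an eigenvalue whose argument is an irrational multiple of $\pi$.
By \cite[Theorem~1.1]{BHR},
\begin{equation}\label{e:bhr}
\dimH K=s\quad\text{if the IFS is strongly irreducible and non-conformal.}
\end{equation}

\subsection{Columns and fibre dimensions}
For $u$ in the unit circle $S^1$, write $\pi_u(x)=\langle u,x\rangle$.
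The next definition extends the fibred systems of \cite{FR} to arbitrary directions.

\begin{definition}
A \emph{column} with normal $u\in S^1$ is a set $\cJ$ of at least two words of equal length for which there is an affine map $f\colon\R\to\R$ with
\[
\pi_u\circ T_\sigma=f\circ\pi_u\qquad\text{for all }\sigma\in\cJ.
\]
\end{definition}

Thus a column is an exact overlap in a projection.
Its maps preserve the line lying over the fixed point of $f$, and act there as similarities with ratios $|\det A_\sigma|/|f'|$.
They generate a self-similar subset $E_\cJ$ of $K$, whose dimension $d$ solves
\[
\sum_{\sigma\in\cJ}\bigl(|\det A_\sigma|/|f'|\bigr)^d=1.
\]
We call the column \emph{dominated} if all these ratios are smaller than $|f'|$.
With the convention $\sup\varnothing=0$, put
\[
c=\sup\{\dimH E_\cJ:\cJ\text{ is a column}\},\qquad
c_*=\sup\{\dimH E_\cJ:\cJ\text{ is a dominated column}\}.
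\]

Subsystems which preserve a line give nothing more.
Indeed, suppose that the maps of a finite prefix-free set of words preserve a line.
The maps they induce transversally to the line commute, so the rearrangements of a long concatenation form a column.
By Stirling's formula, such columns approximate the subsystem in dimension.

\subsection{Statement and discussion of results}
Our first result needs no geometric assumption on the matrices.

\begin{itheorem}\label{it:slice}
Let $K$ be the attractor of an algebraic planar affine IFS satisfying the SSC.
Then, with $L$ ranging over all lines in the plane,
\[
\max_L\dimH(K\cap L)=\max_L\dimA(K\cap L)=\max\{s-1,\,c\}.
\]
\end{itheorem}

The proof is given in Theorem~\ref{t:slice}, which also allows the directions to be restricted.
Our second result concerns the set $K$ itself.

\begin{itheorem}\label{it:assouad}
Let $K$ be the attractor of an algebraic planar affine IFS satisfying the SSC.
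Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] The IFS is dominated and irreducible. In this case put $\bar c=c_*$.
\item[(b)] The IFS is non-conformal and contains an irrational rotation. In this case put $\bar c=c$.
\end{enumerate}
If $s\geq1$ or $\bar c>0$, then
\[
\dimqA K=\dimA K=\max\{s,\,1+\bar c\}.
\]
Otherwise, $\dimqA K=s$ and $\dimA K\leq1$.
\end{itheorem}

In both cases $s=\dimH K$.
In case (a), the last alternative can be sharpened using \cite[Corollary~1.4]{BKY}: either $K$ is Ahlfors regular or $\dimA K=1$.
Fraser and Rutar \cite{FR} showed that the SSC does not prevent $\dimqA K<\dimA K$.
For the sets in Theorem~\ref{it:assouad}, this cannot happen once $\dimA K>1$.
Note also that a single dominated column forces $\dimqA K>1$, however small the Hausdorff dimension may be.

When there are no columns, neither (a) nor (b) is needed.

\begin{icorollary}\label{ic:none}
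Let $K$ be the attractor of an algebraic, strongly irreducible and non-conformal planar IFS which satisfies the SSC and has no columns.
Then
\[
\dimA(K\cap L)\leq\max\{0,\dimH K-1\}\qquad\text{for every line }L.
\]
Moreover, $\dimqA K=\dimH K$ and $\dimA K\leq\max\{1,\dimH K\}$.
\end{icorollary}

These include the conclusions sought for typical systems in \cite[Question~1.6]{BKY}, and Theorem~\ref{it:slice} identifies all algebraic exceptions to the slice bound.
A different sufficient condition for $\dimA K=s$, namely that the projections of the K\"aenm\"aki measure have bounded densities, is due to B\'ar\'any \cite{Bar}.
Explicit examples with and without columns are given in \S\ref{ss:examples}.

The proof begins, in the spirit of \cite{Fur}, by turning the largest slice into an ergodic process of points and directions.
If the associated projections have dimension one, then the slice has dimension at most $s-1$.
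Otherwise we must find columns.
The process need not be Bernoulli and its Lyapunov exponents may come in either order, so \cite{BHR} does not apply.
For self-similar systems on the line, Jordan and Rapaport \cite{JR} handled ergodic measures by means of the $L^q$ theory of \cite{Shm}.
We instead extend Hochman's inverse theorem \cite{Hoc} to summands with small mutual information.
We apply this extension twice, to show that the translations and the directions carry no excess entropy at any exponential scale.
The first application follows the strategy of \cite{Hoc}.
The second compares projections in two nearby directions, an idea familiar from projection theory; see for instance \cite{Orp,Wu2}.

Algebraicity is used only in \S\ref{ss:exact}, to turn very close coincidences into exact ones.
We do not know whether it can be removed.
The exact overlaps conjecture on the line has recently been proved \cite{KK,OAI}, but those theorems concern Bernoulli measures.

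\section{Proofs of main results}
We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$.
Fix $0<\lambda_0\leq\lambda<1$ such that $\lambda_0|v|\leq|A_iv|\leq\lambda|v|$ for all $i$ and $v$.
Let $\delta_0>0$ be the least distance between two of the sets $T_i(K)$.
Let $\D$ be a closed disc centred at $0$ with $T_i(\D)\subset\D$ for all $i$.

\subsection{Symbolic slices and a variational principle}
For $u\in S^1$ and a word $\sigma$, put
\[
a_\sigma(u)=|A_\sigma^\top u|,\qquad
u\cdot\sigma=\frac{A_\sigma^\top u}{a_\sigma(u)},\qquad
r_\sigma(u)=\frac{|\det A_\sigma|}{a_\sigma(u)}.
\]
Then
\begin{equation}\label{e:proj}
\pi_u\circ T_\sigma=a_\sigma(u)\,\pi_{u\cdot\sigma}+\pi_u(T_\sigma0).
\end{equation}
If a line $L$ has normal $u$, then $T_\sigma^{-1}L$ has normal $u\cdot\sigma$, and $T_\sigma$ maps it onto $L$ by a similarity with ratio $r_\sigma(u)$.
We have $a_{\sigma\tau}(u)=a_\sigma(u)a_\tau(u\cdot\sigma)$, and likewise for $r$.
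Both $a_i(u)$ and $r_i(u)$ lie in $[\lambda_0,\lambda]$.

Call a closed set $\cU\subset S^1$ \emph{admissible} if it spans $\R^2$, satisfies $\cU=-\cU$, and is invariant under each map $u\mapsto u\cdot i$.
Let $\cL(\cU)$ be the set of lines with normal in $\cU$.
Define $c(\cU)$ in the same way as $c$, using only columns with normal in $\cU$.
For $d\geq0$ set
\[
Z_n(d)=\sup_{L\in\cL(\cU)}\ \sum_{\substack{\sigma\in\cI^n\\T_\sigma(\D)\cap L\neq\varnothing}}r_\sigma(u_L)^d,
\]
where $u_L$ is a normal of $L$.
This sequence is submultiplicative.
The function $d\mapsto\lim_n\frac1n\log Z_n(d)$ is continuous, is non-negative at $0$, and decreases strictly to $-\infty$.
Denote its zero by $\Delta=\Delta(\cU)$.
By submultiplicativity, $Z_n(\Delta)\geq1$ for all $n$.

\begin{lemma}\label{l:easy}
We have $\dimA(K\cap L)\leq\Delta$ for every $L\in\cL(\cU)$.
Moreover, $\Delta\geq\max\{s-1,c(\cU)\}$.
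\end{lemma}

\begin{proof}
Let $L$ have normal $u\in\cU$.
Let $\Lambda_R$ consist of the minimal words $\sigma$ with $r_\sigma(u)\leq R$ for which $T_\sigma(K)$ meets $L$.
The sets $T_\sigma(K)\cap L$, $\sigma\in\Lambda_R$, have diameter $\lesssim R$.
Two of them, with longest common prefix $\zeta$, are at distance at least $\delta_0r_\zeta(u)\geq\delta_0R$.
So a ball of radius $R$ meets $O(1)$ of them.
If $d>\Delta$ and $r\leq R$, each word of $\Lambda_R$ has at most $(R/\lambda_0r)^d\sum_{n\geq0}Z_n(d)\lesssim(R/r)^d$ extensions in $\Lambda_r$.
This proves the first claim, and hence $\Delta\geq c(\cU)$.

Suppose $s>1$.
The interval $\pi_u(T_\sigma\D)\subset\pi_u(\D)$ has relative length $a_\sigma(u)$.
Averaging over the lines with normal $u\in\cU$ which meet $\D$ gives
\[
Z_n(s-1)\geq\sum_{\sigma\in\cI^n}a_\sigma(u)^{2-s}|\det A_\sigma|^{s-1}.
\]
Fix linearly independent $u,u'\in\cU$.
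Then $\max\{a_\sigma(u),a_\sigma(u')\}\approx\|A_\sigma\|$, so $Z_n(s-1)\gtrsim\sum_{\sigma\in\cI^n}\varphi^s(A_\sigma)$.
Thus $\Delta\geq s-1$.
\end{proof}

By a \emph{process} we mean a stationary sequence $(u_k,\omega_k)_{k\in\Z}$ in $S^1\times\cI$ with $u_k=u_{k-1}\cdot\omega_k$.
We denote its law by $\PP$ and the shift by $S$, and write $\omega_j^k=\omega_j\cdots\omega_k$.
Let $\cF_k$ be the $\sigma$-algebra generated by $(u_j,\omega_j)_{j\leq k}$.
Let $x_k\in K$ be the point with address $\omega_{k+1}\omega_{k+2}\cdots$, and put
\[
t_k=\pi_{u_k}(x_k),\qquad \rho_n=a_{\omega_1^n}(u_0),\qquad z_n=\pi_{u_0}(T_{\omega_1^n}0).
\]
By \eqref{e:proj}, $t_0=z_n+\rho_nt_n$.
Define
\[
h=H(\omega_1\mid\cF_0),\qquad h'=H(\omega_1\mid\cF_0,t_0),\qquad
\chi=-\EE\log a_{\omega_1}(u_0),\qquad\chi'=-\EE\log r_{\omega_1}(u_0),
\]
and $\beta=(h-h')/\chi$.
We shall see that $\beta$ is the dimension of the conditional law of $t_0$.

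For a discrete variable $V$, the symbol $\PP(V\mid\mathcal G)$ denotes the conditional probability of the value which $V$ actually takes.
Put $g_\infty=-\log\PP(\omega_1\mid\cF_0)$ and $g_0=-\log\PP(\omega_1\mid\cF_0,t_0)$; these have means $h$ and $h'$.
Given $\omega_1^k$, the pairs $(u_0,t_0)$ and $(u_k,t_k)$ determine each other.
Therefore
\begin{equation}\label{e:info}
-\log\PP(\omega_{k+1}^{m}\mid\cF_k)=\sum_{j=k}^{m-1}g_\infty\circ S^j,\qquad
-\log\PP(\omega_{k+1}^{m}\mid\cF_k,t_k)=\sum_{j=k}^{m-1}g_0\circ S^j.
\end{equation}

\begin{proposition}\label{p:variational}
There is an ergodic process with $u_0\in\cU$ and $h'\geq\Delta\chi'$.
Moreover, $\dimH(K\cap L)=\Delta$ for some $L\in\cL(\cU)$.
In particular, $\Delta\leq1$.
\end{proposition}

\begin{proof}
For each $n$ choose a line $L$, with normal $u\in\cU$, for which the sum defining $Z_n(\Delta)$ is at least $1/2$.
Choose a random word $\omega_1^n$ from this sum with probability proportional to its term, and extend it by repeating a fixed letter.
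Then
\begin{equation}\label{e:gibbs}
H(\omega_1^n)+\Delta\,\EE\log r_{\omega_1^n}(u)\geq-1.
\end{equation}
Write $T_{\omega_1^k}^{-1}L=\{\pi_{u_k}=\tilde t_k\}$ with $u_k=u\cdot\omega_1^k$.
Let $Q_n$ be the law of $(u_k,\tilde t_k,\omega_{k+1}\omega_{k+2}\cdots)$, where $k$ is uniform in $\{0,\ldots,n-1\}$.
These measures live on a fixed compact space.
Let $Q$ be a subsequential limit.
Its marginal on $\cU\times\cI^\N$ is invariant under $(u,\omega)\mapsto(u\cdot\omega_1,\omega_2\omega_3\cdots)$, so its natural extension is a process.
Since $|\tilde t_k-\pi_{u_k}(x_k)|\lesssim\lambda^{n-k}$, the middle coordinate equals $t_0$ almost surely under $Q$.

Fix $m$.
Conditioning further on $k$ and $\omega_1^k$ gives
\[
H_{Q_n}(\omega_1^m\mid u,\tilde t\,)\geq\frac1n\sum_{k<n}H(\omega_{k+1}^{k+m}\mid\omega_1^k)=\frac mnH(\omega_1^n)-O(m^2/n).
\]
The left side is upper semicontinuous in the measure.
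Indeed, it is the infimum of the integrals of $-\log q(\omega_1^m\mid u,\tilde t\,)$ over continuous, strictly positive probability kernels $q$.
With \eqref{e:gibbs}, we obtain $H(\omega_1^m\mid u_0,t_0)\geq m\Delta\chi'$ for the limiting process.
On the other hand,
\[
\frac1mH(\omega_1^m\mid u_0,t_0)=\frac1m\sum_{k<m}H(\omega_1\mid u_0,t_0,\omega_{1-k}^0)\longrightarrow h'.
\]
So $h'\geq\Delta\chi'$.
Invariant events belong to $\cF_0$ modulo null sets.
Hence $h'$, like $\chi'$, is the average of its values on the ergodic components, and some component satisfies the same inequality.

For this component, the conditional law of $x_0$ given $(\cF_0,t_0)$ is supported on $K\cap L$, where $L=\{\pi_{u_0}=t_0\}$.
By \eqref{e:info} and the ergodic theorem, it gives mass $2^{-nh'+o(n)}$ to $T_{\omega_1^n}(K)$.
This set contains every point of $K\cap L$ whose distance from $x_0$ is less than $\delta_0r_{\omega_1^n}(u_0)=2^{-n\chi'+o(n)}$.
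The mass distribution principle gives $\dimH(K\cap L)\geq h'/\chi'\geq\Delta$ almost surely.
Lemma~\ref{l:easy} gives equality.
\end{proof}

The central result of the paper is the following rigidity theorem.
Its proof occupies \S\S\ref{ss:sums}--\ref{ss:exact}.

\begin{theorem}\label{t:rigid}
Suppose that the IFS is algebraic.
If an ergodic process with $u_0\in\cU$ has $h'>0$ and $\beta<1$, then $c(\cU)\geq h'/\chi'$.
\end{theorem}

We first deduce the slice formula.
Theorem~\ref{it:slice} is the case $\cU=S^1$.

\begin{theorem}\label{t:slice}
Suppose that the IFS is algebraic and that $\cU$ is admissible.
Then
\[
\max_{L\in\cL(\cU)}\dimH(K\cap L)=\max_{L\in\cL(\cU)}\dimA(K\cap L)=\Delta(\cU)=\max\{s-1,c(\cU)\}.
\]
\end{theorem}

\begin{proof}
It remains to prove $\Delta\leq\max\{s-1,c(\cU)\}$, and we may assume $\Delta>0$.
Take the process from Proposition~\ref{p:variational}.
If $\beta<1$, then Theorem~\ref{t:rigid} gives $c(\cU)\geq\Delta$.
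If $\beta\geq1$, then $h\geq\chi+\Delta\chi'$.
Since $\Delta\leq1$, we have $\varphi^{1+\Delta}(A_\sigma)\geq a_\sigma(u)r_\sigma(u)^\Delta$ for every $u$.
Jensen's inequality now gives
\[
\log\sum_{\sigma\in\cI^n}\varphi^{1+\Delta}(A_\sigma)\geq H(\omega_1^n)+\EE\log\varphi^{1+\Delta}(A_{\omega_1^n})\geq n(h-\chi-\Delta\chi')\geq0.
\]
Thus $s\geq1+\Delta$.
\end{proof}

\subsection{Sums of almost independent random variables}\label{ss:sums}
For a point $X$ of $\R$ or $\R^2$, let $[X]_j$ be the dyadic cell of side $2^{-\lfloor j\rfloor}$ which contains it.
We write $I(\,\cdot\,;\cdot\mid\cdot\,)$ for conditional mutual information.
In this subsection all random variables depend on a parameter $n\to\infty$.
We often use the following consequence of counting cells.
If $X,X'$ are uniformly bounded and $N=O(n)$, then
\begin{equation}\label{e:close}
|X-X'|\leq2^{-N+o(n)}\text{ with probability }1-o(1)\quad\Longrightarrow\quad H([X]_N\mid[X']_N)=o(n).
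\end{equation}
In that case $[X]_N$ and $[X']_N$ can be interchanged in any entropy or mutual information, at a cost of $o(n)$.

For a probability measure $\nu$ on $\R$, let $H_m(\nu)$ be its entropy with respect to the dyadic cells of generation $m$.
A \emph{component} of $\nu$ of generation $j$ is obtained by choosing a cell of generation $j$ according to $\nu$, conditioning on it, and rescaling it to $[0,1)$.
We use Hochman's inverse theorem in the following form.

\begin{theorem}[{\cite[Theorem~2.7]{Hoc}}]\label{t:hochman}
For every $\eps>0$ and $l\in\N$ there is $\delta>0$ such that the following holds for all large $m$.
Let $\nu,\nu'$ be probability measures on $[0,1]$ with $H_m(\nu*\nu')<H_m(\nu)+\delta m$.
Then for more than $(1-\eps)m$ values $j\in\{1,\ldots,m\}$, at least one of the following events has probability greater than $1-\eps$:
a component of $\nu$ of generation $j$ has $H_l>(1-\eps)l$;
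a component of $\nu'$ of generation $j$ has $H_l<\eps l$.
\end{theorem}

Let $N\approx n$ be an integer, let $X$ be a uniformly bounded real random variable, and let $W$ take finitely many values.
We call $(X,W)$ \emph{porous} if there is $\beta_0\in(0,1)$ with the following property.
For every $\eps>0$, every sufficiently large $l$, and all $n$ large in terms of $\eps$ and $l$, there are families $\cC_j$ of at most $2^{\beta_0l}$ cells, depending only on $(W,[X]_j)$, such that
\begin{equation}\label{e:porous}
\frac1N\sum_{j=1}^N\bP\bigl([X]_{j+l}\notin\cC_j\bigr)\leq\eps.
\end{equation}
Porosity persists when $W$ is replaced by a variable which determines it.

\begin{proposition}\label{p:sum}
Let $(X,W)$ be porous and let $Y$ be a uniformly bounded real random variable.
Suppose that
\[
I([X]_N;[Y]_N\mid W)=o(N)\qquad\text{and}\qquad I([X+Y]_N;[Y]_N\mid W)=o(N).
\]
Then $H([Y]_N\mid W)=o(N)$.
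\end{proposition}

\begin{proof}
Fix $0<\eps<(1-\beta_0)/4$ and choose $l\geq1/\eps$ as in \eqref{e:porous}.
Take $\delta$ from Theorem~\ref{t:hochman}, and then take $m$ large in terms of $\eps,l,\delta$.
These parameters stay fixed as $n\to\infty$.
Let $i$ range over the multiples of $m$ in $[0,N-m]$, and put $G_i=(W,[X]_i,[Y]_i)$.
Let $\nu_i$ and $\nu_i'$ be the conditional laws of $X$ and $Y$ given $G_i$, rescaled from their cells to $[0,1)$.
Since conditioning decreases entropy, the chain rule gives
\begin{align}
\sum_i\bE H_m(\nu_i)&\geq H([X]_N\mid[Y]_N,W)-o(N),\label{e:sumX}\\
\sum_i\bE H_m(\nu_i')&\geq H([Y]_N\mid[X]_N,W)-o(N)=H([Y]_N\mid W)-o(N).\label{e:sumY}
\end{align}
It also gives
\[
I([X]_{i+m};[Y]_{i+m}\mid G_i)\leq I([X]_{i+m};[Y]_{i+m}\mid W)-I([X]_i;[Y]_i\mid W).
\]
The right side telescopes, so the average over $i$ of the left side tends to $0$.
By Pinsker's inequality, the joint law of $[X]_{i+m}$ and $[Y]_{i+m}$ given $G_i$ is, on average, within $o(1)$ in total variation of the product of its marginals.
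These laws have at most $4^m$ atoms, so entropy is uniformly continuous on them.
Moving $X$ and $Y$ within their cells of generation $i+m$ changes the entropy of $[X+Y]_{i+m}$ by $O(1)$.
Also, $G_i$ leaves only two possibilities for $[X+Y]_i$.
Consequently, with absolute implied constants,
\begin{align*}
\sum_i\bE H_m(\nu_i*\nu_i')
&\leq\sum_iH([X+Y]_{i+m}\mid G_i)+O(N/m)+o(N)\\
&\leq H([X+Y]_N\mid W)+O(N/m)+o(N)\\
&\leq H([X]_N\mid[Y]_N,W)+O(N/m)+o(N).
\end{align*}
The last line uses the second hypothesis.

Now choose $i$ uniformly at random.
By \eqref{e:sumX}, the difference $H_m(\nu_i*\nu_i')-H_m(\nu_i)$ has mean $O(1)$.
By concavity it is bounded below by $-O(1)$.
Since $m$ is large, it is less than $\delta m$ with probability at least $1-\eps$.

Let $U(\nu)$ be the probability that a component of $\nu$, of a generation chosen uniformly in $\{1,\ldots,m\}$, has $H_l>(1-\eps)l$.
By the chain rule, $H_m(\nu_i')/m$ differs by $O(l/m)$ from the mean of $H_l/l$ over such components of $\nu_i'$.
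Theorem~\ref{t:hochman} therefore gives
\[
\bE H_m(\nu_i')/m\leq\bE U(\nu_i)+O(\eps).
\]
The components of $\nu_i$ are the rescaled laws of $X$ given $(G_i,[X]_j)$, for $i<j\leq i+m$, and this information determines $\cC_j$.
If such a law gives mass $p$ to the cells outside $\cC_j$, then it has $H_l\leq1+\beta_0l+pl$.
So $H_l>(1-\eps)l$ forces $p\geq(1-\beta_0)/2$.
By \eqref{e:porous}, $\bE U(\nu_i)\leq2\eps/(1-\beta_0)+o(1)$.
Now use \eqref{e:sumY} and let $\eps\to0$.
\end{proof}

\subsection{Entropy of projections}
Until the end of \S\ref{ss:exact}, we fix an ergodic process with $h'>0$ and $\beta<1$.
Let $\mu_k$ be the conditional law of $t_k$ given $\cF_k$.
The next proof adapts the argument of Feng and Hu \cite{FH}.

\begin{lemma}\label{l:exact}
Almost surely, $-\log\mu_k(B(t_k,2^{-N}))=\beta N+o(k+N)$ as $k+N\to\infty$ with $k,N\geq0$.
\end{lemma}

\begin{proof}
Put $\mu_0^i=\PP(\omega_1=i,\ t_0\in\cdot\mid\cF_0)$ and
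\[
g_r=-\log\frac{\mu_0^{\omega_1}(B(t_0,r))}{\mu_0(B(t_0,r))}.
\]
By differentiation of measures, $g_r\to g_0$ almost surely as $r\to0$.
The Besicovitch covering theorem gives $\PP(\sup_rg_r>y)\lesssim2^{-y}$, so $\sup_rg_r$ is integrable.

We have $\mu_0^{\omega_1}(B(t_0,r))=2^{-g_\infty}\mu_1(B(t_1,r/\rho_1))$.
Fix $D>\max\{1,\diam K\}$, so that $\mu_m(B(t_m,D))=1$.
Iterating gives, for $0\leq k\leq m$,
\begin{equation}\label{e:telescope}
-\log\mu_k\bigl(B(t_k,D\rho_m/\rho_k)\bigr)=\sum_{j=k}^{m-1}(g_\infty\circ S^j-g_r\circ S^j)\big|_{r=D\rho_m/\rho_j}.
\end{equation}
Let $\psi_l=\sup_{r\leq D\lambda^l}|g_r-g_0|$, so that $\EE\psi_l\to0$.
For each $l$, replacing $g_r$ by $g_0$ in \eqref{e:telescope} causes an error of at most
\[
\sum_{0\leq j<m}\psi_l\circ S^j+\sum_{m-l\leq j<m}\psi_0\circ S^j=m\,\EE\psi_l+o(m).
\]
By the ergodic theorem, \eqref{e:telescope} therefore equals $(m-k)\beta\chi+o(m)$, uniformly in $k$.
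Also $\log(\rho_m/\rho_k)=-(m-k)\chi+o(m)$.
To finish, place $2^{-N}$ between two consecutive radii $D\rho_m/\rho_k$; the relevant $m$ is $O(k+N+1)$.
\end{proof}

We now condition on a typical past and write $\bP=\PP(\,\cdot\mid\cF_0)$.
\emph{Until the end of \S\ref{ss:exact}, entropies are computed with respect to $\bP$.}
In particular, $u_0$ is a constant, and conditioning on $\cF_k$ means conditioning on $\omega_1^k$.
The past is chosen so that Lemma~\ref{l:exact}, the identities \eqref{e:info}, and the countably many instances of the ergodic theorem needed below hold $\bP$-almost surely.

\begin{lemma}\label{l:entropy}
Let $k,m,N=O(n)$ be non-negative integers.
\begin{enumerate}
\item[(i)] $H(\omega_{k+1}^{k+m}\mid\omega_1^k)=mh+o(n)$.
\item[(ii)] $H([t_k]_N\mid\omega_1^k)=\beta N+o(n)$.
Moreover, with probability $1-o(1)$, the cell $[t_k]_N$ belongs to a family of $2^{\beta N+o(n)}$ cells determined by $\omega_1^k$.
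\item[(iii)] If $N\geq\chi m$, then $I([t_k]_N;\omega_{k+1}^{k+m}\mid\omega_1^k,[t_k]_{\chi m})=o(n)$.
\item[(iv)] If $N\approx n$, then $(t_k,\omega_1^k)$ is porous.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the chain rule and apply the ergodic theorem to the entropy of the conditional law of $\omega_1$ given $\cF_0$.
This is a bounded function with mean $h$.

The lower bound in (ii) follows from Lemma~\ref{l:exact}, since $[t_k]_N\subset B(t_k,2^{-N})$.
For the rest, note that the points $t$ with $\mu_k(B(t,2^{-N}))\geq2^{-\beta N-\eps n}$ lie in $O(2^{\beta N+\eps n})$ cells.
For every $\eps>0$, the point $t_k$ is one of them with probability $1-o(1)$.

For (iii), part (ii) gives $H([t_k]_N\mid\omega_1^k,[t_k]_{\chi m})=\beta(N-\chi m)+o(n)$.
Given $\omega_1^{k+m}$, the point $t_k$ is the image of $t_{k+m}$ under a known similarity with ratio $2^{-\chi m+o(n)}$.
So (ii) gives the same value for $H([t_k]_N\mid\omega_1^{k+m},[t_k]_{\chi m})$.

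For (iv), put $\beta_0=(1+\beta)/2$, fix $\eta>0$, and let
\[
J_j=-\log\bP([t_k]_{j+l}\mid[t_k]_j,\omega_1^k).
\]
Choose $j$ uniformly in $\{1,\ldots,N\}$.
By (ii) and the chain rule, $\bE J_j\leq\beta l+o(1)$.
We claim that, for large $l$ and then large $n$,
\begin{equation}\label{e:lower-info}
\bP\bigl(J_j\leq(\beta-2\eta)l\bigr)\leq2\eta.
\end{equation}
Call a time $p$ \emph{bad} if $\mu_p(B(t_p,2^{-l}/\lambda_0))>2^{-(\beta-\eta)l}$.
By Lemma~\ref{l:exact} and the ergodic theorem, the density of bad times tends to $0$ as $l\to\infty$.
Let $p_j$ be the first $p\geq k$ with $\rho_p/\rho_k\leq2^{-j}$.
This is a stopping time of size $O(n)$, and each value is taken for boundedly many $j$.
Hence $\bP(p_j\text{ is bad})\leq\eta$ for large $l$ and $n$.

Given $j$ and $\cF_{p_j}$, there are $O(1)$ possibilities for $[t_k]_j$.
Each contains at most $2^{(\beta-2\eta)l}$ cells of generation $j+l$ on which $J_j\leq(\beta-2\eta)l$.
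If $p_j$ is not bad, then the cell $[t_k]_{j+l}$ has conditional mass at most $2^{-(\beta-\eta)l}$.
So the probability in \eqref{e:lower-info} is at most $\eta+O(2^{-\eta l})$, which proves the claim.

Since $J_j\geq0$, the claim gives $\bE(\beta l-J_j)_+\leq4\eta l$, and hence $\bE(J_j-\beta l)_+\leq5\eta l$.
Thus $\bP(J_j>\beta_0l)\leq5\eta/(\beta_0-\beta)$.
Let $\cC_j$ consist of the cells with mass at least $2^{-\beta_0l}$ given $([t_k]_j,\omega_1^k)$, and take $\eta$ small.
\end{proof}

The next lemma replaces independence.
It says that an approximation to the current direction retains almost all the information which the past holds about the future.

\begin{lemma}\label{l:indep}
Let $\sigma=\omega_1^n$ and $\tau=\omega_{n+1}^{n+m}$, where $m=O(n)$.
Let $W$ be a function of $\sigma$, and let $\hat u\in S^1$ be a function of $W$.
Suppose that
\[
\max_{0\leq j\leq m}\bigl|\hat u\cdot\omega_{n+1}^{n+j}-u_{n+j}\bigr|\to0\quad\text{in probability.}
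\]
Then $I(\sigma;\tau\mid W)=o(n)$.
\end{lemma}

\begin{proof}
Let $\eps>0$.
Approximate the conditional law of $\omega_1$ given $\cF_0$ in $L^1(\PP)$ by a continuous function of $u_0$ and finitely many past letters, and mix it with a small multiple of the uniform law.
This gives $l\in\N$ and a continuous, strictly positive probability kernel $q$ with
\[
-\EE\log q(\omega_1\mid u_0,\omega_{1-l}^0)\leq h+\eps.
\]
By Gibbs' inequality,
\[
H(\tau\mid W)\leq l\log\#\cI-\sum_{j=l}^{m-1}\bE\log q\bigl(\omega_{n+j+1}\bigm|\hat u\cdot\omega_{n+1}^{n+j},\ \omega_{n+j+1-l}^{n+j}\bigr).
\]
Since $\log q$ is bounded and uniformly continuous, we may replace $\hat u\cdot\omega_{n+1}^{n+j}$ by $u_{n+j}$ at a cost of $o(n)$.
The ergodic theorem then bounds the right side by $m(h+\eps)+o(n)$.
Finally, $H(\tau\mid\sigma)=mh+o(n)$.
\end{proof}

\subsection{Concentration of translations and directions}
Put $w_n=A_{\omega_1^n}^\top u_0=\rho_nu_n$.
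The map $\pi_{u_0}\circ T_{\omega_1^n}$ is $x\mapsto\langle w_n,x\rangle+z_n$.
We first study its translation part.

\begin{proposition}\label{p:translations}
For every $R>\chi$, we have $H([z_n]_{Rn}\mid w_n,[t_0]_{\chi n})=o(n)$.
\end{proposition}

\begin{proof}
Put $\sigma=\omega_1^n$ and $N=\lfloor Rn\rfloor$.
By \eqref{e:close}, we may interchange $[t_0]_{\chi n}$ and $[z_n]_{\chi n}$.
We apply Proposition~\ref{p:sum} with
\[
X=t_0,\qquad Y=-z_n,\qquad W=(w_n,[z_n]_{\chi n}).
\]
Porosity follows from Lemma~\ref{l:entropy}(iv) with $k=0$.
Both $Y$ and $W$ are functions of $\sigma$, so Lemma~\ref{l:entropy}(iii) gives
\[
I([X]_N;[Y]_N\mid W)\leq I([t_0]_N;\sigma\mid[z_n]_{\chi n})=o(n).
\]
Next, choose $m=O(n)$ with $\lambda^m\leq2^{-N}$ and put $\tau=\omega_{n+1}^{n+m}$.
The pair $(W,\tau)$ determines $X+Y=\langle w_n,x_n\rangle$ to within $O(2^{-N})$.
By Lemma~\ref{l:indep} with $\hat u=u_n$,
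\[
I([X+Y]_N;[Y]_N\mid W)\leq I(\tau;\sigma\mid W)+O(1)=o(n).
\]
The conclusion follows.
\end{proof}

We now show that the direction $u_n$ is almost deterministic.
The projections of a thin strip in two nearby directions differ by a small multiple of the coordinate along the strip.
That coordinate has positive entropy because $h'>0$.
Unless the directions are extremely close, this contradicts Proposition~\ref{p:sum}.

\begin{proposition}\label{p:directions}
For every $R>0$, we have $H([u_n]_{Rn})=o(n)$.
\end{proposition}

\begin{proof}
Put $\kappa=-\log\lambda\in(0,\chi]$.
Given $b_0>0$, let
\[
b_1=b_0(1+\kappa/\chi),\qquad N_0=\lfloor b_0\chi n\rfloor,\qquad N=\lfloor b_1\chi n\rfloor,\qquad U=[u_n]_{N_0}.
\]
It suffices to prove
\begin{equation}\label{e:window}
H([u_n]_N\mid U)=o(n).
\end{equation}
Indeed, finitely many applications give $H([u_n]_{Rn})\leq b_0\chi n+o(n)$, and $b_0$ is arbitrary.

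\emph{Step 1: two directions with a common future.}
Let $\sigma=\omega_1^n$.
Let $\tau$ consist of the next $\lfloor b_1n\rfloor$ letters, and let $\tau_0$ be the prefix of $\tau$ of length $\lfloor b_0n\rfloor$.
Choose a unit vector $\hat u\in U$ depending only on $U$.
Almost surely, uniformly for $j\leq b_1n$,
\[
\bigl|\hat u\cdot\omega_{n+1}^{n+j}-u_{n+j}\bigr|\lesssim2^{-N_0}\lambda^j\frac{\rho_n}{\rho_{n+j}}
\leq2^{-b_0\chi n+b_1(\chi-\kappa)n+o(n)}=2^{-b_0\kappa^2n/\chi+o(n)}.
\]
So Lemma~\ref{l:indep} gives
\begin{equation}\label{e:sigma-tau}
I(\sigma;\tau\mid U)=o(n).
\end{equation}
Let $\sigma'$ have the same conditional law as $\sigma$ given $(U,\tau)$, and let it be conditionally independent of the whole process given $(U,\tau)$.
Put $u=u_0\cdot\sigma=u_n$ and $u'=u_0\cdot\sigma'$.
Both lie in $U$, and the law of $(\sigma,\sigma',\tau)$ is symmetric in $\sigma$ and $\sigma'$.
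Moreover,
\begin{equation}\label{e:copy}
I(\sigma';\tau\mid\sigma)\leq H(\sigma'\mid U)-H(\sigma'\mid U,\tau)=I(\sigma;\tau\mid U)=o(n).
\end{equation}

\emph{Step 2: the difference of the projections has small entropy.}
Fix $p\in K$ and put
\[
y=T_\tau(p),\qquad\xi=\pi_u(y),\qquad\xi'=\pi_{u'}(y),\qquad Y=\xi'-\xi,\qquad W=(\sigma,\sigma',[\xi]_{N_0}).
\]
We have $|\xi-t_n|\leq2^{-N+o(n)}$.
By Lemma~\ref{l:entropy}(iii) and \eqref{e:close},
\[
I([\xi]_N;\tau_0\mid\sigma,[\xi]_{N_0})=o(n).
\]
Every variable here is a function of $(\sigma,\tau)$.
By the chain rule, adding $\sigma'$ to the conditioning therefore increases this quantity by at most $I(\sigma';\tau\mid\sigma)$.
Using \eqref{e:copy}, symmetry, and $|\xi-\xi'|\lesssim2^{-N_0}$, we obtain
\begin{equation}\label{e:both}
I([\xi]_N;\tau_0\mid W)=o(n),\qquad I([\xi']_N;\tau_0\mid W)=o(n).
\end{equation}
The pair $(W,\tau_0)$ determines $[Y]_N$ up to $O(1)$ choices, because
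\[
\bigl|Y-\langle u'-u,T_{\tau_0}(p)\rangle\bigr|\lesssim2^{-N_0}\lambda^{b_0n}\approx2^{-N}.
\]
Also, $t_n$ and $t_n+Y$ are within $2^{-N+o(n)}$ of $\xi$ and $\xi'$ respectively.
Thus \eqref{e:both} and Lemma~\ref{l:entropy}(iv) verify the hypotheses of Proposition~\ref{p:sum} for $X=t_n$.
We conclude that
\begin{equation}\label{e:Ysmall}
H([Y]_N\mid W)=o(n).
\end{equation}

\emph{Step 3: the two directions are very close.}
Fix $0<\eps<b_0\chi$ and let $\cE$ be the event $|u-u'|\geq2^{-N+\eps n}$, which is determined by $W$.
We show that $\bP(\cE)\to0$.
On $\cE$, the unit vectors $u$ and $(u'-u)/|u'-u|$ are almost orthogonal.
So $(W,[Y]_N)$ determines $y$ to within $O(2^{-\eps n})$.
Choose $0<\eps'<b_1$ with $\lambda_0^{\eps'}>2^{-\eps}$, and let $\tau_1$ be the prefix of $\tau$ of length $k=\lfloor\eps'n\rfloor$.
Distinct cylinders of generation $k$ are at distance at least $\delta_0\lambda_0^k$.
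Hence, for large $n$, the pair $(W,[Y]_N)$ determines $\tau_1$ on $\cE$.
By \eqref{e:Ysmall}, and since conditioning decreases entropy,
\begin{equation}\label{e:prefix}
\bE\bigl[-\mathbf 1_\cE\log\bP(\tau_1\mid W,t_n)\bigr]\leq\bE\bigl[-\mathbf 1_\cE\log\bP(\tau_1\mid W)\bigr]=o(n).
\end{equation}
By the conditional independence of $\sigma'$ and \eqref{e:copy},
\[
I(\tau_1;W\mid\sigma,t_n)\leq I(\sigma';\tau\mid\sigma)+H([\xi]_{N_0}\mid t_n)=o(n).
\]
The left side is the mean of
\[
\Lambda=\log\frac{\bP(\tau_1\mid W,t_n)}{\bP(\tau_1\mid\sigma,t_n)}.
\]
Since $\bE2^{-\Lambda}\leq1$, the negative part of $\Lambda$ has mean $O(1)$, and so $\bE|\Lambda|=o(n)$.
We may therefore replace $W$ by $\sigma$ on the left of \eqref{e:prefix}.
But \eqref{e:info} gives $-\log\bP(\tau_1\mid\sigma,t_n)=kh'+o(n)$ almost surely.
Thus $\bP(\cE)kh'=o(n)$, and $\bP(\cE)\to0$ because $h'>0$.

As $\eps$ was arbitrary, \eqref{e:close} gives $H([u]_N\mid\sigma')=o(n)$.
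By conditional independence,
\[
H([u]_N\mid U,\tau)=H([u]_N\mid U,\tau,\sigma')=o(n).
\]
Together with \eqref{e:sigma-tau}, this proves \eqref{e:window}.
\end{proof}

\subsection{Exact overlaps}\label{ss:exact}
Assume now that the IFS is algebraic.
Call a number depending on $n$ \emph{$n$-bounded} if it is algebraic of degree $O(1)$ and absolute logarithmic height $O(n)$.
We use standard facts about heights \cite[Chapter~1]{BoGu}.
Sums, products and quotients of boundedly many $n$-bounded numbers are $n$-bounded.
So are the roots of a non-zero polynomial of degree at most two with $n$-bounded coefficients.
By Liouville's inequality, a non-zero $n$-bounded number has modulus at least $2^{-O(n)}$.

For $\sigma\in\cI^n$, the entries of $A_\sigma$ and $T_\sigma0$ are $n$-bounded.
Indeed, they lie in a fixed number field, they become algebraic integers when multiplied by the $n$th power of a fixed integer, and their conjugates have modulus at most $2^{O(n)}$.

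\begin{lemma}\label{l:algebraic}
The vector $u_0$ has algebraic coordinates $\PP$-almost surely.
\end{lemma}

\begin{proof}
Otherwise there is a typical past for which $u_0$ is parallel to $(1,\theta)$ with $\theta$ transcendental.
Put $e(x)=(1,x)$.
Let $\mathcal P_n$ consist of the non-zero polynomials among
\begin{equation}\label{e:polys}
\det\bigl(A_\sigma^\top e(x),A_{\sigma'}^\top e(x)\bigr),\qquad\langle e(x),T_\sigma0-T_{\sigma'}0\rangle\qquad(\sigma,\sigma'\in\cI^n).
\end{equation}
We claim that for some $R>\chi$ and infinitely many $n$,
\begin{equation}\label{e:dioph}
|F(\theta)|\geq2^{-Rn}\qquad\text{for all }F\in\mathcal P_n.
\end{equation}
The argument is that of Shmerkin and Solomyak in the proof of \cite[Theorem~1.6]{Hoc}.
If \eqref{e:dioph} fails for a large $R$, then some $F\in\mathcal P_n$ has a complex root $\theta_n$ with $|\theta-\theta_n|\leq2^{-(R-C)n/2}$.
Here $C$ does not depend on $R$.
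If this happens for all large $n$, and $R$ is large enough, then the $n$-bounded numbers $\theta_n-\theta_{n+1}$ eventually vanish.
So $\theta$ is algebraic, which is a contradiction.

Consider large $n$ satisfying \eqref{e:dioph}, and put $N=(R+1)n$.
If two words $\sigma,\sigma'$ give the same value of $[u_n]_N$, then the first polynomial in \eqref{e:polys} vanishes identically.
This means that $A_\sigma$ and $A_{\sigma'}$ are proportional.
The determinant of $A_\sigma$ takes only polynomially many values.
Hence Proposition~\ref{p:directions} gives $H(A_{\omega_1^n})=o(n)$.
In the same way, $[z_n]_N$ determines $T_{\omega_1^n}0$.
By the SSC, the map $T_{\omega_1^n}$ determines $\omega_1^n$.
Proposition~\ref{p:translations} and Lemma~\ref{l:entropy}(ii) now give
\[
H(\omega_1^n)\leq H(A_{\omega_1^n})+H([t_0]_{\chi n})+H([z_n]_N\mid w_n,[t_0]_{\chi n})=(h-h')n+o(n).
\]
Since $h'>0$, this contradicts Lemma~\ref{l:entropy}(i).
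\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
By Lemma~\ref{l:algebraic}, there is an algebraic vector $u\in\cU$ with $p=\PP(u_0=u)>0$.
Fix a typical past with $u_0=u$.
By the ergodic theorem, $\bP(u_n=u)\geq p/2$ for infinitely many $n$, and we consider only these $n$.
Let $\eps>0$.

We first count the values of $\rho_n$ on the event $u_n=u$.
Cut $\omega_1^n$ at the times $k$ with $u_k=u$.
Each resulting word $\zeta$ satisfies $u\cdot\zeta=u$, and $\rho_n$ is the product of the numbers $a_\zeta(u)$.
By the ergodic theorem there is $M$ such that, with probability $1-o(1)$, the words longer than $M$ have total length at most $\eps n$.
Now $\rho_n$ is determined by the concatenation of the long words and the number of occurrences of each short word.
So, outside an event of probability $o(1)$, it takes at most $2^{O(\eps)n}$ values.

The numbers $z_n$ are $n$-bounded, so $[z_n]_{Rn}$ determines $z_n$ when $R$ is large.
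Proposition~\ref{p:translations} therefore gives $H(z_n\mid w_n,[t_0]_{\chi n})=o(n)$.
By Markov's inequality, with probability $1-o(1)$ the number $z_n$ lies in a set of size $2^{\eps n}$ determined by $(w_n,[t_0]_{\chi n})$.

Combine these two counts with Lemma~\ref{l:entropy}(ii), \eqref{e:info} and the ergodic theorem.
For large $n$ we obtain an event of probability at least $p/3$ on which
\[
u_n=u,\qquad\bP(\omega_1^n)\leq2^{-(h-\eps)n},\qquad r_{\omega_1^n}(u)\geq2^{-(\chi'+\eps)n},
\]
and on which $(\rho_n,z_n)$ takes at most $2^{(h-h'+O(\eps))n}$ values.
At least $(p/3)2^{(h-\eps)n}$ words occur on this event.
So there is a set $\cJ$ of at least $2^{(h'-O(\eps))n}$ of them which share one value $(\rho,z)$.
By \eqref{e:proj}, $\pi_u\circ T_\sigma=\rho\,\pi_u+z$ for every $\sigma\in\cJ$.
Thus $\cJ$ is a column when $\eps$ is small, and
\[
\dimH E_\cJ\geq\frac{h'-O(\eps)}{\chi'+\eps}.
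\]
Let $\eps\to0$.
\end{proof}

\subsection{Assouad and quasi-Assouad dimensions}
The next three results do not use algebraicity.
The tangent argument in the first follows \cite{BKR,BKY}.

\begin{proposition}\label{p:upper}
Let $\cU$ be admissible.
Then $\dimA K\leq1+\Delta(\cU)$.
If $\Delta(\cU)=0$, then $\dimqA K\leq s$.
\end{proposition}

\begin{proof}
By \cite[Proposition~5.7]{KOR}, there are $x_j\in K$ and $R_j>0$ such that the sets $F_j=R_j^{-1}(K-x_j)\cap B(0,1)$ converge in the Hausdorff metric to a set $F$ with $\dimH F=\dimA K$.
Let $\tau_j$ be the longest word with $K\cap B(x_j,R_j)\subset T_{\tau_j}(K)$.
Then $F_j=G_j(K_j)$, where $G_j=R_j^{-1}(T_{\tau_j}-x_j)$ and $K_j\subset K$ has diameter at least $\delta_0$.
Write the linear part of $G_j$ as
\[
x\mapsto p_j\langle e_j,x\rangle e_j'+q_j\langle f_j,x\rangle f_j',
\]
where $p_j\geq q_j>0$ and $(e_j,f_j)$, $(e_j',f_j')$ are orthonormal bases.
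Note that $q_j\leq2/\delta_0$.
Pass to a subsequence along which the bases converge to $(e,f)$ and $(e',f')$, the sets $K_j$ converge to $K_\infty\subset K$, and $p_j$ converges in $[0,\infty]$.

If $p_j$ is bounded, then $F$ is an affine image of $K_\infty$, and $\dimH F\leq s\leq1+\Delta$ by Lemma~\ref{l:easy}.
Suppose that $p_j\to\infty$.
Then $K_\infty$ lies in a line with normal $e$.
If $u\in\cU$ is not orthogonal to $e'$, then $u\cdot\tau_j\to\pm e$, so $e\in\cU$.
The maps $\pi_{f_j'}\circ G_j$ are uniformly Lipschitz, so $\pi_{f'}(F)$ is a Lipschitz image of $K_\infty$.
By Lemma~\ref{l:easy}, $\dimH F\leq1+\dimH K_\infty\leq1+\Delta$.

Now assume $\Delta=0$.
Fix linearly independent $u,u'\in\cU$ and $\eps>0$.
Consider the minimal words $\sigma$ with $\|A_\sigma\|\leq R$ for which $T_\sigma(K)$ meets $B(x,R)$.
Each $T_\sigma(\D)$ lies within $O(R)$ of $x$, and its image under $\pi_u$ or $\pi_{u'}$ has length $\gtrsim R$.
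So each meets one of a fixed family of $O(1)$ lines in $\cL(\cU)$.
The number of these words is therefore $\lesssim\sum_{n\lesssim\log(2/R)}Z_n(0)\lesssim R^{-\eps}$.
Each $T_\sigma(K)$ can be covered by $N_{r/R}(K)\lesssim(R/r)^{s+\eps}$ balls of radius $r$.
If $r\leq R^{1/\theta}$, then $R^{-\eps}\leq(R/r)^{\eps\theta/(1-\theta)}$.
Let $\eps\to0$ and then $\theta\to1$.
\end{proof}

For the lower bound we need to map thin strips around a column to sets which are roughly square.

\begin{lemma}\label{l:stretch}
Let $\cJ$ be a column with normal $u$.
Suppose that $\cJ$ is dominated, or that the IFS is non-conformal and contains an irrational rotation.
Use orthonormal coordinates with $u=(1,0)$.
Then for every $0<\eps\leq1$ there is a word $\tau$ of length $O(\log(2/\eps))$ such that
\[
A_\tau=\|A_\tau\|\,M\diag(1,\eps),\qquad\text{where }\|M\|,\|M^{-1}\|\lesssim1.
\]
\end{lemma}

\begin{proof}
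For a line $V$ through the origin, put $\phi(A,V)=\|A|_V\|^2/|\det A|$.
Then $\phi(AA',V)=\phi(A,A'V)\phi(A',V)$.
We claim that there is a sequence $\zeta_1,\zeta_2,\ldots$, taken from a finite set of words, such that
\[
\phi(A_{\zeta_j},V_{j-1})\leq\tfrac12,\qquad\text{where }V_0=u^\perp\text{ and }V_j=A_{\zeta_j}V_{j-1}.
\]
If $\cJ$ is dominated, repeat a fixed power of one of its words.
In the other case, let $A$ be the matrix giving the irrational rotation.
Then $\phi(A^k,V)\leq C$ for all $k$ and $V$.
By non-conformality, some $A_\zeta$ has $\phi(A_\zeta,V)<1/(2C)$ on a non-empty open set of lines.
By minimality and compactness, every line is moved into this set by one of finitely many powers $A^k$.
The words giving the matrices $A_\zeta A^k$ prove the claim.

Choose orthonormal frames whose second vectors span the lines $V_j$.
In these frames, $A_{\zeta_j}$ is a scalar multiple of $\left(\begin{smallmatrix}1&0\\p_j&q_j\end{smallmatrix}\right)$ with $|p_j|\lesssim1$ and $1\lesssim|q_j|\leq1/2$.
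So $A_{\zeta_j}\cdots A_{\zeta_1}$ is a scalar multiple of $\left(\begin{smallmatrix}1&0\\O(1)&q_1\cdots q_j\end{smallmatrix}\right)$.
Stop when $|q_1\cdots q_j|\approx\eps$.
\end{proof}

A column produces approximate products inside $K$.
Irreducibility allows us to project these products to sums and to repeat the construction, until one factor contains an interval.

\begin{proposition}\label{p:lower}
Suppose that the IFS is strongly irreducible and that $\cJ$ is as in Lemma~\ref{l:stretch}.
Then $\dimqA K\geq1+\dimH E_\cJ$.
\end{proposition}

\begin{proof}
Choose coordinates so that $u=(1,0)$ and $E_\cJ=\{0\}\times E$.
The map $f$ associated with $\cJ$ is then linear.
Let $\delta>0$ be small.
Implied constants may depend on the integer $m$ below, but not on $\delta$.
We prove the following statement by induction on $m$.
\begin{itemize}
\item[$(\ast_m)$] There are $z_0\in\R$, a scale $\delta^{O(1)}\lesssim\gamma\lesssim1$, and a set $Z=p_1E+\cdots+p_mE$ with all $|p_j|\approx1$, such that every point of $z_0+\gamma Z$ is within $O(\gamma\delta)$ of $\pi_u(K)$.
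\end{itemize}
For $m=0$, take $Z=\{0\}$ and $\gamma=1$.

Assume $(\ast_m)$.
Let $k$ be minimal with $\lambda^k\leq\delta$, and write $f^k(t)=\alpha t$, so that $\delta^{O(1)}\lesssim|\alpha|\leq\delta$.
Given $z\in Z$ and $e\in E$, choose $x\in K$ with $\pi_u(x)=z_0+\gamma(z+O(\delta))$, and choose $\sigma\in\cJ^k$ with $(0,e)\in T_\sigma(K)$.
Then
\[
T_\sigma(x)=\bigl(\alpha z_0+\alpha\gamma(z+O(\delta)),\ e+O(\delta)\bigr).
\]
Apply $T_\tau$, where $\tau$ is given by Lemma~\ref{l:stretch} with $\eps=|\alpha|\gamma$.
Absorbing the sign of $\alpha$ into $M$, we find $y\in\R^2$ and $\delta^{O(1)}\lesssim\gamma'\lesssim\delta$ such that
\begin{equation}\label{e:product}
\text{every point of }y+\gamma'M(Z\times E)\text{ is within }O(\gamma'\delta)\text{ of }K.
\end{equation}
By strong irreducibility, there are three fixed words $\zeta$ for which the vectors $A_\zeta^\top u$ are pairwise non-parallel.
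For at least one of them, the inner products of $A_\zeta^\top u$ with both columns of the matrix $M$ have modulus $\approx1$.
Applying $\pi_u\circ T_\zeta$ to \eqref{e:product} proves $(\ast_{m+1})$.

We next show that $Z$ contains an interval of length $\approx1$ when $m$ is large.
Take distinct $\sigma,\sigma'\in\cJ$.
The words $(\sigma\sigma')^2$ and $(\sigma'\sigma)^2$ act on the invariant line with the same ratio $\vartheta\in(0,1)$ and with different fixed points.
So $E$ contains a similar copy of
\[
C=\Bigl\{\sum_{i\geq0}e_i\vartheta^i:e_i\in\{0,1\}\Bigr\}.
\]
Fix $m\geq\vartheta^{-3}$.
The set $C$ is symmetric and contains $\vartheta C$.
Hence there is $d_0\approx1$ such that each $p_jE$ contains a translate of $d_jC$ with $d_j\in[d_0,d_0/\vartheta]$.
So $Z$ contains a translate of the set of subsums of the numbers $d_j\vartheta^i$.
Each of these numbers is at most the sum of the strictly smaller ones, since $d_j\vartheta^i\leq md_0\vartheta^{i+2}$.
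By the greedy algorithm (Kakeya's criterion), the subsums fill an interval of length $\approx1$.

Now \eqref{e:product} gives a ball centred in $K$, of radius $R\approx\gamma'$, whose intersection with $K$ needs $\gtrsim\delta^{-1-\dimH E}$ balls of radius $r=\gamma'\delta$ to cover it.
Since $\gamma'\gtrsim\delta^{O(1)}$, we have $r\leq R^{1/\theta}$ for some fixed $\theta<1$.
Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:assouad}]
In case (b) the IFS is strongly irreducible, and we take $\cU=S^1$.

In case (a), every $A_\sigma$ has real eigenvalues of different moduli.
Each line in a finite invariant family would therefore be an eigenline of every $A_i$, so the IFS is again strongly irreducible.
By \cite{BG}, the matrices $A_i^\top$ map some non-empty proper subset of the projective line, which is a finite union of closed intervals, into its interior.
Let $\cU$ be the corresponding set of unit vectors; it is admissible.
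The repelling eigenline of $A_\sigma^\top$ cannot belong to this set.
If it did, it would lie in the interior, and the images of a neighbourhood under powers of $A_\sigma^\top$ would have dense union.
So every column with normal in $\cU$ is dominated.

In both cases $c(\cU)\leq\bar c$.
Theorem~\ref{t:slice} and Proposition~\ref{p:upper} give $\dimA K\leq\max\{s,1+\bar c\}$.
By \eqref{e:bhr}, $\dimqA K\geq s$.
By Proposition~\ref{p:lower}, $\dimqA K\geq1+\bar c$ if $\bar c>0$.
This proves the first assertion.
If $s<1$ and $\bar c=0$, then $\Delta(\cU)=0$, and Proposition~\ref{p:upper} gives the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ic:none}]
By Theorem~\ref{t:slice}, $\Delta(S^1)=\max\{0,s-1\}$.
Now apply Lemma~\ref{l:easy}, Proposition~\ref{p:upper} and \eqref{e:bhr}.
\end{proof}

\begin{remark}
For algebraic strongly irreducible systems satisfying neither (a) nor (b), our arguments give bounds in place of a formula.
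We always have $\dimA K\leq\max\{s,1+c\}$, and $\dimqA K\geq1+c_*$ whenever $c_*>0$.
\end{remark}

\subsection{Two explicit examples}\label{ss:examples}
The matrices $P=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $Q=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ generate a free semigroup.
The two eigenlines of a positive matrix in $\mathrm{SL}_2(\Z)$ have Galois conjugate irrational slopes.
So two such matrices with a common eigenline commute.
This makes it easy to find all columns in the following examples.

\begin{example}
Let $v_1,\ldots,v_9$ enumerate $\{0,\frac38,\frac34\}^2$ in any order, and put
\[
T_j(x)=\frac1{8j+4}\begin{pmatrix}1&1\\j&j+1\end{pmatrix}x+v_j\qquad(1\leq j\leq9).
\]
Since $T_j([0,1]^2)\subset v_j+[0,\frac14]^2$, the SSC holds.
The integer matrices are $Q^jP$, and they generate a free semigroup.
Distinct words of equal length therefore have no common eigenline.
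So the IFS is irreducible and has no columns, and it is dominated because the matrices are positive.
The lower right entry of each $A_j$ exceeds $1/8$.
Hence $\sum_{\sigma\in\cI^n}\|A_\sigma\|\geq(9/8)^n$, and $s>1$.
By Theorems~\ref{it:slice} and~\ref{it:assouad},
\[
\dimA K=\dimH K=s>1,\qquad\max_L\dimA(K\cap L)=s-1.
\]
\end{example}

\begin{example}
Let $g=(1+\sqrt5)/2$ and let $\eps>0$ be a small rational number.
Put
\[
T_1(x)=\eps PQx,\qquad T_2(x)=\eps PQx+(-1,g),\qquad T_3(x)=\eps QPx+(1,0).
\]
This IFS is algebraic, dominated and irreducible, and it satisfies the SSC.
The vector $(-1,g)$ is an eigenvector of $PQ$ with eigenvalue $g^{-2}$.
So $\{1,2\}$ is a dominated column, of dimension $\log2/\log(g^2/\eps)$.

No dominated column is larger.
By freeness, all words in a column have the letter $3$ in the same positions.
If there are $n$ other positions, then the column has at most $2^n$ words.
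Let $w$ be the positive eigenvector of $PQ$.
Then $PQw=g^2w$ and $QPw\geq w$ coordinatewise, so the integer matrix of each word has spectral radius at least $g^{2n}$.
The ratios of a dominated column are therefore at most $(\eps/g^2)^n$.
By Theorem~\ref{it:assouad},
\[
\dimqA K=\dimA K=1+\frac{\log2}{\log(g^2/\eps)},
\]
whereas $\dimH K\to0$ as $\eps\to0$.
\end{example}

\end{document}
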